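\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\V}{\mathfrak V}
\newcommand{\e}{\mathbf e}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cs}{cs}

\begin{document}

\title[Uniqueness of tangent cones]{Uniqueness of tangent cones for instantons in dimension six and on almost Hermitian manifolds}
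\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Anti-self-dual instanton, tangent cone, almost complex manifold, Quillen determinant}

\begin{abstract}
We prove that tangent cones of $\Omega$-anti-self-dual instantons are unique in dimension six, for every smooth $2$-form $\Omega$. The same holds in all dimensions for Hermitian-Yang-Mills connections over almost Hermitian manifolds. The results apply at every point of an Uhlenbeck limit of smooth instantons, and at every isolated singularity of finite energy. The link of the cone may be singular, and energy may concentrate during the blow-up. Both the limiting connection and the bubbling cycle are shown to be independent of the sequence of scales. No integrability is assumed. The main tool is a second monotonicity formula, which combines the determinant of a Cauchy-Riemann operator on a curve in the projectivized tangent space with a Green current for that curve.
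\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Tangent cones of $\Omega$-ASD instantons}
Consider an oriented Riemannian $n$-manifold $M$, $n>4$, with a smooth $(n-4)$-form $\Omega$, which need not be closed. A unitary connection $A$ is an \emph{$\Omega$-ASD instanton} if
\begin{equation}\label{eqn:asd}
*F_A+F_A\wedge\Omega=0 .
\end{equation}
Equivalently, at each point $x$ the form part of $F_A$ lies in
$$
\V_x=\{\sigma\in\Lambda^2T_x^*M : *\sigma+\sigma\wedge\Omega_x=0\}.
$$
The basic example is an almost Hermitian manifold of dimension $2m$, with fundamental form $\omega_M$ and $\Omega=\omega_M^{m-2}/(m-2)!$. Here $\V_x=\su(m)$ is the space of primitive $(1,1)$-forms, and \eqref{eqn:asd} is the Hermitian-Yang-Mills (HYM) equation $F_A^{0,2}=0$, $\Lambda F_A=0$. For $m=3$ this includes the instantons on nearly K\"ahler and on symplectic six-manifolds.

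The program of Donaldson, Thomas and Segal \cite{DT,DSe} requires an understanding of the singular solutions that arise as limits of smooth ones. The compactness theory is due to Tian \cite{Tian} when $d\Omega=0$, and to Chen and Wentworth \cite{CW} in general. A sequence $A_\nu$ of bounded energy has a subsequence which converges, modulo gauge and off a closed set of codimension four, to an instanton $A$, while $|F_{A_\nu}|^2dV$ converges to a measure $\mu$. We work with the following class.

\begin{defi}\label{defi:limiting}
A \emph{limiting instanton at $x\in M$} is a pair $(A,\mu)$ obtained in this way from smooth $\Omega$-ASD instantons $A_\nu$ of fixed rank over a punctured ball $B\setminus\{x\}$, with $\sup_\nu\int_B|F_{A_\nu}|^2dV<\infty$.
\end{defi}

This covers every point of every limit of smooth instantons of bounded energy. Since the sequence may be constant, it also covers every isolated singularity of finite energy.

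If $(A,\mu)$ is dilated at $x$ by factors tending to infinity, a subsequence converges to a dilation invariant pair $(A_c,\eta)$ on $T_xM$, called a \emph{tangent cone}. We regard two tangent cones as equal if the measures coincide and the connections are gauge equivalent off the singular set. Whether the tangent cone depends on the chosen scales is left open in \cite{Tian} and in \cite[Sec.\ 5.2]{CW}.

Two methods have given positive answers. The first descends from the work of Simon \cite{Simon} and requires a cone with smooth link. Yang \cite{Yang} used it for Yang-Mills connections with $|F_A|\leq Cr^{-2}$. Caniato and Parise \cite{CP} treated cones with an isolated singularity, allowing $d\Omega\neq0$, by a log-epiperimetric inequality. However, curvature can concentrate along rays during the blow-up, even when $A$ itself has an isolated singularity (see \cite{CS1,CS2}, and \cite{YLi} for related examples). The second method is algebro-geometric. After earlier results in \cite{JSW,CS1,CS2}, Chen and Sun \cite{CS3} showed that over a K\"ahler manifold the tangent cone is determined by the stalk of the reflexive sheaf of holomorphic sections. As noted in \cite{CW}, their argument applies to any Hermitian metric on a complex manifold. This method allows bubbling, but it starts from a coherent sheaf, and there is no such sheaf when the almost complex structure is not integrable.

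Without integrability, uniqueness of tangent cones is known for pseudo-holomorphic integral cycles \cite{PR,Bellettini} and for a class of weakly holomorphic maps \cite{CR}. To our knowledge it has remained open for connections.

\subsection{Main results}
Six is the lowest dimension in which HYM connections have non-removable singularities. In this dimension we answer the question for all $\Omega$.

\begin{thm}\label{thm:six}
Let $\dim M=6$ and let $\Omega$ be any smooth $2$-form. Then every limiting instanton at a point $x\in M$ has a unique tangent cone at $x$.
\end{thm}

This is deduced from a result in all even dimensions, whose only hypothesis concerns $\Omega$ at the point $x$.

\begin{thm}\label{thm:main}
Let $n=2m\geq 6$, and suppose that $\V_x\subset\su(m)$ for some orthogonal complex structure on $T_xM$. Then every limiting instanton $(A,\mu)$ at $x$ has a unique tangent cone at $x$. Moreover, if $r$ is the distance to $x$ and $r_0$ is small,
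\begin{equation}\label{eqn:log}
\int_{B_{r_0}(x)}|\log r|\; r^{4-n}\,|\iota_{\partial_r}F_A|^2\,dV<\infty .
\end{equation}
\end{thm}

The usual monotonicity formula gives \eqref{eqn:log} without the logarithm. Combining Theorem \ref{thm:main} with the description of cones in Proposition \ref{prop:cone}, we can attach algebraic invariants to singularities over non-integrable structures.

\begin{cor}\label{cor:almost}
Over any almost Hermitian manifold of dimension at least six, a limiting HYM connection at $x$ has a unique tangent cone. It therefore determines polystable reflexive sheaves $\G_\beta$ of slopes $\beta\in[0,1)$, and an effective cycle of codimension two, on the complex projective space $\PP(T_xM)$.
\end{cor}

\begin{cor}\label{cor:planes}
In the situation of Theorem \ref{thm:six}, there are finitely many $2$-planes in $T_xM$ such that, near $x$ and outside any conical neighborhood of these planes, $A$ is smooth and $|F_A|\leq Cr^{-2}$. If one tangent cone has $\eta=|F_{A_c}|^2dV$, this holds on a whole punctured neighborhood of $x$.
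\end{cor}

\begin{rmk}
\begin{itemize}
\item Real bundles are covered by complexifying, since two metric connections with isomorphic complexifications are isomorphic. For HYM connections with nonzero Einstein constant, the results apply to the induced connection on the endomorphism bundle.
\item For limiting instantons over a complex manifold we get a different proof of the uniqueness in \cite{CS3}. We do not recover the identification of the cone made there. For the moduli theory of conically singular instantons in dimension six, see \cite{GW}.
\item The hypothesis of Theorem \ref{thm:main} fails for ${\rm Spin}(7)$-instantons, and we prove nothing about them or about $G_2$-instantons. Nor do we treat singular connections outside the class of Definition \ref{defi:limiting}.
\end{itemize}
\end{rmk}

The difficulty is that, with $t=\log r$, the speed $\iota_{\partial_t}F_A$ of the rescaled connection is only known to be square integrable in $t$. We look for quantities whose variation is quadratic in the speed. Choose a curve $C\subset\PP(T_xM)$ of high degree that misses the singularities of one tangent cone. In Section \ref{sec:curve} we average $A$ over the Hopf circles above $C$, and get a path of Cauchy-Riemann operators on $C$. This path moves by complex gauge transformations, up to an integrable error. Its image in the moduli space of semistable bundles on $C$ therefore has small length, and this fixes the connection $A_c$.

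The bubbling cycle is invisible near $C$. In Section \ref{sec:cycle} we detect it by pairing $\tr(F_A\wedge F_A)$ with a Green current for $C$. The derivative of this pairing is expressed through the Chern-Simons functional of the circle bundle over $C$, which is in turn expressed through the derivative of a determinant. The outcome is the monotonicity formula \eqref{eqn:second}. The theorems are proved in Section \ref{sec:proofs}.

Several ideas come from earlier work. The use of Quillen's determinant and of restriction to divisors in the study of HYM connections is Donaldson's \cite{Donaldson}. The fact that determinants on curves see both the sheaf and the cycle underlies the work of Li \cite{JLi} and of Greb, Sibley, Toma and Wentworth \cite{GSTW}. Playing the connectedness of the set of tangent cones against algebraic rigidity is the strategy of Donaldson and Sun \cite{DSu} and of Chen and Sun.

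\section{The structure of tangent cones}\label{sec:cones}

\subsection{Monotonicity and $\epsilon$-regularity}\label{sec:mono}
Fix a limiting instanton $(A,\mu)$ at $x$ and a sequence $A_\nu$ defining it. Using normal coordinates and $t=\log r$, identify a punctured neighborhood of $x$ with a half cylinder $\{t<t_*\}\subset\R\times S^{n-1}$. Dilations become translations. From now on norms and volume forms refer to the product metric, unless otherwise stated. Passing to a subsequence, define the weak limits
$$
\e=\lim|F_{A_\nu}|^2dV,\qquad
\rho=\lim|\iota_{\partial_t}F_{A_\nu}|^2dV,\qquad
T=\lim\tr(F_{A_\nu}\wedge F_{A_\nu}).
$$
The current $T$ is closed, and $|T|\leq C\e$. For an interval $I$ we abbreviate $\e(I\times S^{n-1})$ to $\e(I)$, and similarly for $\rho$.

The monotonicity formula of \cite[Sec.\ 2.1]{CW} holds for $A_\nu$ on balls centered at $x$. The puncture is harmless: the proof tests the equation against a vector field $\zeta(r)r\partial_r$, and cutting this off on $B_\epsilon(x)$ costs at most a constant times the energy in $B_{2\epsilon}(x)$. Hence the density $\Theta=\lim_{r\to0}r^{4-n}\mu(B_r(x))$ exists, and
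\begin{equation}\label{eqn:mono}
\sup_t\e([t-1,t])<\infty,\qquad \rho((-\infty,t_*))<\infty .
\end{equation}

Let $\e_s$ be the pullback of $\e$ by $t\mapsto t+s$. We recall the following from \cite[Secs.\ 2--5]{CW}. Any sequence $s_j\to-\infty$ has a subsequence along which $\e_{s_j}$ converges to a translation invariant measure $\eta$, whose mass per unit length is determined by $\Theta$. The set $\Sigma$ where $\eta$ has $(n-4)$-density at least $\epsilon_0^2$ is closed and has locally finite $\mathcal H^{n-4}$-measure. The measure $\eta|_\Sigma$ is at most $C\mathcal H^{n-4}|_\Sigma$, and has density at least $\epsilon_0^2$ at almost every point of $\Sigma$. Off $\Sigma$, the translates of $A$ converge smoothly modulo gauge to an $\Omega_x$-ASD instanton $A_c$, with $\iota_{\partial_t}F_{A_c}=0$ and $\eta=|F_{A_c}|^2dV$. This is the tangent cone $(A_c,\eta)$, written on the cylinder. It is also the limit of a diagonal sequence of translates of the $A_\nu$. We may assume that the translates of $T$ converge to a closed current $T_c$.

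We will use $\epsilon$-regularity in the following form.
\begin{itemize}
\item[(R)] If $K$ is compact and disjoint from $\Sigma$, there are a neighborhood $K'$ of $K$ and a weak neighborhood $\mathcal U$ of $\eta$ with the following property. Whenever $s\ll0$ and $\e_s\in\mathcal U$, the convergence $A_\nu\to A$ is smooth on the translate of $K'$ by $s$, and $F_A$ and all its covariant derivatives are bounded there independently of $s$.
\end{itemize}

\subsection{Hermitian-Yang-Mills cones}
Until Section \ref{sec:six} we assume the hypothesis of Theorem \ref{thm:main}, and identify $T_xM$ with $\C^m$. Types and orientations refer to this constant complex structure $J$. Let $p:\C^m\setminus\{0\}\to\PP=\PP^{m-1}$ be the projection. We usually omit $p^*$ for forms. Put
$$
d^c=i(\db-\partial),\qquad \xi=J\partial_t,\qquad \alpha=d^ct,\qquad \omega=d\alpha .
$$
Then $\xi$ generates the Hopf action, $\alpha(\xi)=1$, and $\omega$ is the Fubini-Study form giving area $2\pi$ to a line. The Euclidean K\"ahler form is $\omega_0=r^2(dt\wedge\alpha+\omega/2)$. Set $\Omega_0=\omega_0^{m-2}/(m-2)!$.

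Let $\Pi$ be the orthogonal projection of $\Lambda^2$ onto $\su(m)$. At a point $y$, equation \eqref{eqn:asd} reads $K_yF=0$, for a matrix $K_y$ depending smoothly on $y$. As $\ker K_x\subset\su(m)$, we have $1-\Pi=LK_x$ for some $L$. So the curvature of any instanton satisfies
\begin{equation}\label{eqn:almost}
(1-\Pi)F=\mathcal RF,\qquad \mathcal R=L(K_x-K_y),
\end{equation}
and on the cylinder $\mathcal R$ and all its derivatives are $O(e^t)$.

\begin{lem}\label{lem:T}
The components of $T$ that are not of type $(2,2)$ are bounded by $Ce^t\e$. With $c_m=2^{m-1}(m-2)!$,
$$
|T\wedge r^{4-n}\Omega_0-\e|\leq Ce^t\e,\qquad
|T\wedge\omega^{m-2}-c_m\rho|\leq Ce^t\e .
$$
\end{lem}

\begin{proof}
By \eqref{eqn:almost}, it suffices to check the corresponding pointwise identities for $F=\Pi F$. Then $\tr F^2$ has type $(2,2)$, and $\tr F^2\wedge r^{4-n}\Omega_0=|F|^2dV$. Write
$$
F=f\,dt\wedge\alpha+dt\wedge b+\alpha\wedge b'+F_h
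$$
with $b,b',F_h$ horizontal. We have $|b|=|b'|$, and the contraction of $F_h$ with $\sigma=\omega/2$ is $-f$. Thus
$$
\tr F^2\wedge dt\wedge\alpha\wedge\frac{\sigma^{m-3}}{(m-3)!}=(|F_h|^2-|f|^2)\,dV .
$$
Subtracting this from $|F|^2dV=(|f|^2+2|b|^2+|F_h|^2)dV$ leaves
$$
\tr F^2\wedge\frac{\sigma^{m-2}}{(m-2)!}=2(|f|^2+|b|^2)\,dV=2|\iota_{\partial_t}F|^2dV . \qedhere
$$
\end{proof}

We use the following results of Bando and Siu \cite{BS}. A Hermitian-Einstein bundle of finite energy, defined off a closed set of locally finite codimension four measure, extends to a reflexive sheaf. The metric is smooth wherever this sheaf is locally free, hence off an analytic set of complex codimension at least three. Over a compact K\"ahler manifold the sheaf is a parallel orthogonal sum of stable sheaves of the same slope, and it determines the connection up to gauge. In addition, $\tr(F\wedge F)$ is closed across the singular set (see \cite{SW} or \cite[Sec.\ 7.1]{CW}).

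The next statement is known in the integrable case \cite{Tian,JSW,CS1}, and the proof is essentially the same. Let $N$ be the factorial of the rank of $A$.

\begin{prop}\label{prop:cone}
Let $(A_c,\eta)$ be a tangent cone.
\begin{enumerate}
\item $\Sigma$ is the cone over an algebraic subset of $\PP$ of codimension at least two.
\item $T_c=\tr(F_{A_c}\wedge F_{A_c})+p^*Z$, where $Z$ is a finite combination, with positive real coefficients, of subvarieties of $\PP$ of codimension two. Moreover, $\eta=T_c\wedge r^{4-n}\Omega_0$.
\item There are polystable reflexive sheaves $\G_\beta$ on $\PP$, of slope $\beta\in\frac1N\Z\cap[0,1)$, with Hermitian-Einstein connections $B^c_\beta$, such that
$$
A_c=\bigoplus_\beta\,(p^*B^c_\beta+i\beta\alpha).
$$
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:T}, $T_c$ has type $(2,2)$ and $\eta=T_c\wedge r^{4-n}\Omega_0$. The connection $A_c$ is HYM, so $D=T_c-\tr F_{A_c}^2$ is closed. It has dimension $n-4$ and satisfies $|D|\leq C\mathcal H^{n-4}|_\Sigma$. A normal $k$-current carried by a set of $\sigma$-finite $\mathcal H^k$-measure is rectifiable with real multiplicities \cite[Sec.\ 8]{AK}. Since $D$ has type $(2,2)$, its tangent planes are complex. Since $D\wedge r^{4-n}\Omega_0=\eta|_\Sigma$, it is positive, and its Lelong numbers are bounded below almost everywhere. By Siu's theorem on the analyticity of the upper level sets of Lelong numbers \cite{Siu}, $D$ is a locally finite positive combination of subvarieties.

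Away from the support of $D$ and from the singular set of the reflexive extension of $A_c$, the measure $\eta$ has density zero. So $\Sigma$ is the union of these two analytic sets. It is invariant under real dilations, hence under $\C^*$, and Chow's theorem gives (1) and (2).

Since $F_{A_c}$ has type $(1,1)$, we also have $\iota_\xi F_{A_c}=0$. The holonomy $\exp(2\pi\nabla_\xi)$ around the Hopf circles is therefore parallel. On its eigenbundle with eigenvalue $e^{2\pi i\beta}$, $\beta\in[0,1)$, the connection $A_c-i\beta\alpha$ is pulled back from a connection $B^c_\beta$ on $\PP\setminus p(\Sigma)$. The form $iF_{B^c_\beta}-\beta\omega$ is primitive, of type $(1,1)$, and square integrable. Hence $B^c_\beta$ defines a polystable reflexive sheaf $\G_\beta$ of slope $\beta$. Its degree $\beta\rank\G_\beta$ is an integer, so $N\beta\in\Z$.
\end{proof}

\subsection{Restriction to curves}
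Given degrees $d_1,\dots,d_{m-2}$, a \emph{test curve} is a complete intersection $C=\{f_1=\dots=f_{m-2}=0\}\subset\PP$ with $\deg f_k=d_k$, such that each scheme $\{f_1=\dots=f_k=0\}$ is smooth. By Proposition \ref{prop:cone}, a general test curve misses $p(\Sigma)$ for a given tangent cone.

\begin{lem}\label{lem:restriction}
The degrees can be chosen, depending only on $m$, the rank and $\Theta$, so that the following hold for every test curve $C$.
\begin{enumerate}
\item If $C$ misses the singular set of a tangent cone, each $\G_\beta|_C$ is polystable.
\item If $C$ misses the singular sets of two tangent cones and $\G_\beta|_C\cong\G'_\beta|_C$ for all $\beta$, then $A_c$ and $A_c'$ are gauge equivalent.
\end{enumerate}
\end{lem}

\begin{proof}
We use Langer's form of Bogomolov's restriction theorem \cite[Thm.\ 5.2]{Langer}. Let $\F$ be a slope stable torsion free sheaf on a smooth polarized variety, and let $D$ be a smooth divisor in $|\mathcal O(a)|$ with $\F|_D$ torsion free. Then $\F|_D$ is stable once $a$ exceeds a bound depending only on upper bounds for the rank and the discriminant of $\F$. The restriction of a reflexive sheaf to a smooth divisor is torsion free. Taking the reflexive hull preserves stability and does not increase the discriminant. We may thus iterate. Given bounds on rank and discriminant, there are $d_1,\dots,d_{m-2}$ such that a stable reflexive sheaf on $\PP$ within these bounds is stable on every test curve along which it is locally free.

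We apply this to the stable summands of the sheaves $\G_\beta$ and $\mathcal Hom(\G_\beta,\G'_\beta)$, for all pairs of tangent cones. These have slopes in $[0,1)$ and carry Hermitian-Einstein connections whose energy is bounded in terms of $\Theta$ and the rank. The closed current $\tr(F\wedge F)$ represents $-8\pi^2{\rm ch}_2$, as one sees on a plane missing the singular set. So the discriminants are bounded, and (1) follows.

In (2), the stable summands of $\G_\beta$ and $\G'_\beta$ can be matched in pairs $\F,\F'$ with $\F|_C\cong\F'|_C$. Some stable summand of $\mathcal Hom(\F,\F')$ then restricts to a stable bundle of degree zero with a nonzero section. This summand must have rank one, so it is $\mathcal O_\PP$. Thus there is a nonzero map $\F\to\F'$, which is an isomorphism by stability. Hence $\G_\beta\cong\G'_\beta$, and the connections are gauge equivalent.
\end{proof}

We fix such degrees, large enough that test curves have genus at least two, and write $d=d_1\cdots d_{m-2}$.

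\section{Reduction to a curve}\label{sec:curve}

\subsection{Regular intervals}
We do not yet know that the singular sets of different tangent cones are close to each other, so a fixed curve can only be used on certain ranges of scales.

\begin{defi}
Let $\N\subset\PP$ be a connected open set containing a test curve, and let $I_j$ be compact intervals with $\max I_j\to-\infty$. A tangent cone \emph{belongs to} $(I_j)$ if it is the limit along a subsequence of some $s_j\in I_j$. The intervals are \emph{regular over $\N$} if $p(\Sigma)\cap\overline\N=\emptyset$ for every cone belonging to them.
\end{defi}

This section and the next are devoted to the following statement.

\begin{prop}\label{prop:key}
Suppose that the intervals $I_j=[s_j,s_j']$ are regular over $\N$, and that $s_j$ and $s'_j$ define tangent cones $(A_c,\eta)$ and $(A'_c,\eta')$. Then these cones are equal.
\end{prop}

Fix such intervals. We discard finitely many of them whenever convenient. Let $I_j^+$ be the $1$-neighborhood of $I_j$, and put
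$$
U_j=\{t\in I_j^+\}\cap p^{-1}(\N),\qquad \delta(t)=\rho([t-1,t+1])+e^t .
$$
By (R) and compactness, $F_A$ and its derivatives are uniformly bounded on a neighborhood of $U_j$ of fixed size. By \eqref{eqn:mono},
\begin{equation}\label{eqn:delta}
\sup_{I_j^+}\delta\to0,\qquad \int_{I_j^+}\delta\,dt\to0 .
\end{equation}
For tensors on $U_j$, the notation $O(\cdot)$ will mean a bound, uniform in $j$, on the tensor and on each of its covariant derivatives.

\begin{lem}\label{lem:speed}
On $U_j$, both $\iota_{\partial_t}F_A$ and $\iota_\xi F_A$ are $O(\delta^{1/2})$.
\end{lem}

\begin{proof}
Dilate so that the point in question lies on the unit sphere, and use the Euclidean metric. Let $X=r\partial_r=\partial_t$ and $b=\iota_XF_A$. By the Bianchi identity, $d_Ab$ is the covariant Lie derivative of $F_A$ along $X$. This derivative commutes with $\Pi$, so \eqref{eqn:almost} gives $(1-\Pi)d_Ab=O(e^t)$. We also have $*F_A=-F_A\wedge\Omega_0+O(e^t)$, so that $d_A^*F_A=O(e^t)$, and hence $d_A^*b=-\iota_Xd_A^*F_A=O(e^t)$.

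The operator $(d_A^*,(1-\Pi)d_A)$ on $1$-forms has injective symbol, because $\su(m)$ contains no nonzero decomposable form. Interior elliptic estimates now bound $b$ and its derivatives by a constant times $\rho([t-1,t+1])^{1/2}+e^t$. Finally, $\iota_\xi F_A=-b\circ J+O(e^t)$.
\end{proof}

\subsection{Averaging over Hopf circles}
Let $E\to U_j$ be the bundle carrying $A$, and let $h=\exp(2\pi\nabla_\xi)$ be the holonomy along the Hopf circles. It is a unitary automorphism of $E$, and $\nabla_\xi h=0$. By Proposition \ref{prop:cone}, $h^N\to1$ uniformly on $U_j$. Using the principal logarithm, define
$$
\phi=\frac{i}{2\pi N}\log h^N,\qquad \mathsf L=\nabla_\xi+i\phi .
$$
Then $\phi$ is Hermitian, $\nabla_\xi\phi=0$, and $\sup_{U_j}|\phi|\to0$. Since $\exp(2\pi N\mathsf L)=1$, the operator $\mathsf L$ generates a unitary action of $\R/2\pi N\Z$ on $E$, covering the Hopf action. Let $\bar A$ be the average of $A$ under this action, and put $a=A-\bar A$.

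The automorphism $\exp(2\pi\mathsf L)$ is parallel for $\bar A$, and has eigenvalues $e^{2\pi i\beta}$ with $\beta\in\frac1N\Z\cap[0,1)$. On the corresponding eigenbundle, $\mathsf L-i\beta$ generates an action of $\R/2\pi\Z$. So this eigenbundle is the pullback of a Hermitian bundle $V_\beta\to I_j^+\times\N$. As $\nabla_\xi$ commutes with $\mathsf L$, averaging does not change it. Therefore $\iota_\xi a=0$, and
\begin{equation}\label{eqn:Abar}
\bar A=\bigoplus_\beta\big(p^*B_\beta+i(\beta-\phi)\alpha\big)
\end{equation}
for unitary connections $B_\beta$ on $V_\beta$. Using parallel transport in $t$, we regard $B_\beta$ as a path $B_\beta(t)$ of connections over $\N$. We write $B=\bigoplus B_\beta$, and regard $\beta$ as an endomorphism of $V=\bigoplus V_\beta$.

This construction is gauge equivariant and continuous in $A$. Applied to a tangent cone, it returns $\phi=0$, $a=0$, and the connections $B_\beta^c$ of Proposition \ref{prop:cone}. The rank of $V_\beta$ is constant over $I_j^+$, and so for large $j$ it equals the rank of the sheaf $\G_\beta$ of the cone $(A_c,\eta)$. Similarly, $V_\beta$ has slope $d\beta$ on test curves in $\N$.

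\begin{lem}\label{lem:flow}
The tensors $d_A\phi$, $a$ and $\iota_\xi d_{\bar A}a$ are $O(\delta^{1/2})$, and
\begin{equation}\label{eqn:flow}
\frac{\partial B^{0,1}}{\partial t}=\db_B\phi+O(\delta).
\end{equation}
\end{lem}

\begin{proof}
Extend $\nabla_\xi$ to forms as the covariant Lie derivative, so that $[\nabla_\xi,d_A]=\iota_\xi F_A$. Integrating around a Hopf circle and using Lemma \ref{lem:speed}, we get $d_Ah=O(\delta^{1/2})$, and hence $d_A\phi=O(\delta^{1/2})$. Since $\bar A$ is invariant, the derivative of $a$ under the action is
$$
[\mathsf L,d_A]=\iota_\xi F_A-i\,d_A\phi=O(\delta^{1/2}).
$$
As $a$ has mean zero, it follows that $a=O(\delta^{1/2})$. The tensor $\iota_\xi d_{\bar A}a$ differs from this derivative by $i[\phi,a]$, so it obeys the same bound.

Now average the identity $F_A=F_{\bar A}+d_{\bar A}a+a\wedge a$. The linear term disappears. The Hopf action preserves types and $F_A^{0,2}=O(e^t)$, so $F_{\bar A}^{0,2}=O(\delta)$. On the other hand, the mixed terms in the curvature of \eqref{eqn:Abar} are $dt\wedge\partial_tB-i\,d_B\phi\wedge\alpha$, where $d_B$ is taken along $\N$. Since $\alpha^{0,1}=i\db t$, their $(0,2)$-part is $\db t\wedge(\partial_tB^{0,1}-\db_B\phi)$. This proves \eqref{eqn:flow}.
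\end{proof}

\subsection{The limiting connection}

\begin{prop}\label{prop:connection}
The connection of every tangent cone belonging to $(I_j)$ is gauge equivalent to $A_c$.
\end{prop}

\begin{proof}
Fix a test curve $C\subset\N$ and a slope $\beta$. Semistable bundles on $C$ of given rank and degree have a projective moduli space, whose points are the isomorphism classes of polystable bundles \cite{HL}. Embed it in a projective space, and let $q$ be the classifying map, defined on the open set of semistable Cauchy-Riemann operators in a high Sobolev completion. The map $q$ is invariant under complex gauge transformations. It is holomorphic, since locally it factors through the holomorphic projection to a finite dimensional Kuranishi slice.

By Lemma \ref{lem:restriction}(1), any sequence $B_\beta(t_j)|_C$ with $t_j\in I_j$ subconverges smoothly, modulo unitary gauge, to a connection defining a polystable bundle. Hence for large $j$ and all $t\in I_j$ the operator $\db_{B_\beta(t)}|_C$ is semistable, and $dq$ is uniformly bounded at these points. The term $\db_B\phi$ in \eqref{eqn:flow} is tangent to the complex gauge orbit, so $dq$ annihilates it. The path $q(B_\beta(t)|_C)$, $t\in I_j$, thus has length at most a constant times $\int_{I_j}\delta\,dt$, which tends to zero.

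It follows that all cones belonging to $(I_j)$ have the same restrictions $\G_\beta|_C$. Now apply Lemma \ref{lem:restriction}(2).
\end{proof}

\section{The bubbling cycle}\label{sec:cycle}

We keep the setting of Proposition \ref{prop:key}. It remains to show that the cycles $Z$ and $Z'$ of the two cones agree. Let $C\subset\N$ be any test curve, and let $Y\subset S^{2m-1}$ be the circle bundle over $C$, oriented by $\alpha\wedge\omega$. Constants may depend on the curve. Put $\|\phi\|_C^2=\int_C\tr(\phi^2)\,\omega$, a function of $t\in I_j^+$.

\subsection{Determinants and the Chern-Simons functional}
A theorem of Faltings \cite{Faltings} states that a semistable bundle on a smooth projective curve has $H^0=H^1=0$ after tensoring with a suitable nonzero vector bundle. Choose such a bundle $W_\beta$ for $\G_\beta|_C$, and let $w_\beta$ be its rank. Give $W_\beta$ a Hermitian metric with
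\begin{equation}\label{eqn:W}
\frac{i}{w_\beta}\tr F_{W_\beta}+\pi\,c_1(TC)=-\beta\omega ,
\end{equation}
where $c_1(TC)$ is the Chern form of the induced metric. The two sides have the same integral by Riemann-Roch, so \eqref{eqn:W} can be arranged by a conformal change.

Let $D_\beta(t)$ be the Cauchy-Riemann operator on $V_\beta|_C\otimes W_\beta$ defined by $B_\beta(t)$. By Proposition \ref{prop:connection}, $B_\beta(t)|_C$ converges modulo unitary gauge to $B^c_\beta|_C$, uniformly for $t\in I_j^+$. So $D_\beta(t)$ is invertible for large $j$. Using zeta-regularized determinants, define
$$
\ell(t)=\sum_\beta\frac1{w_\beta}\log\det D_\beta(t)^*D_\beta(t).
$$
On invertible operators, $\log\det D^*D$ is invariant under unitary gauge transformations. It is differentiable, and its differential is integration against a form that depends continuously on the connection \cite{Quillen}. In particular, $\ell$ converges uniformly on $I_j^+$ to a constant.

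Next, let $\cs(t)$ be the Chern-Simons functional of $A$ on $\{t\}\times Y$ relative to $p^*B(t)$. That is, with $b=A-p^*B$,
$$
\cs(t)=\int_{\{t\}\times Y}\tr\Big(2b\wedge F_B+b\wedge d_Bb+\tfrac23\,b\wedge b\wedge b\Big).
$$
Put $c_0=4\pi^2d\sum_\beta\beta^2\rank\G_\beta$.

\begin{lem}\label{lem:cs}
We have $\cs\to c_0$ uniformly on $I_j^+$, and
$$
\cs-c_0=-4\pi^2\frac{d\ell}{dt}-2\pi\|\phi\|_C^2+O(\delta).
$$
\end{lem}

\begin{proof}
Replacing $A$ by $\bar A$ changes $\cs$ by
$$
\int_Y\tr\Big(2a\wedge F_{\bar A}+a\wedge d_{\bar A}a+\tfrac23\,a\wedge a\wedge a\Big).
$$
The first term vanishes, since $a$ has mean zero and $F_{\bar A}$ is invariant. Since $\iota_\xi a=0$ and $\dim Y=3$, the third term vanishes, and the second involves only $a$ and $\iota_\xi d_{\bar A}a$. By Lemma \ref{lem:flow} the change is $O(\delta)$. For $\bar A$ we have $b=i(\beta-\phi)\alpha$, and so
\begin{align*}
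\cs&=2\pi\int_C\tr\big(2(\beta-\phi)\,iF_B-(\beta-\phi)^2\omega\big)+O(\delta)\\
&=c_0-4\pi\int_C\tr\big(\phi\,(iF_B-\beta\omega)\big)-2\pi\|\phi\|_C^2+O(\delta).
\end{align*}
Here we used $\int_C\omega=2\pi d$ and the fact that $V_\beta|_C$ has slope $d\beta$. The first assertion follows because $\phi\to0$.

For the second, recall the anomaly formula (cf.\ \cite{Quillen,Donaldson}). If $D$ is invertible and $\dot D=D\phi-\phi D$ with $\phi$ Hermitian, the variation of $\Tr(D^*D)^{-z}$ is
$$
-2z\big(\Tr\phi\,(D^*D)^{-z}-\Tr\phi\,(DD^*)^{-z}\big).
$$
At $z=0$ the bracket is the integral of $\phi$ against the local index density. The variation of $\log\det D^*D$ is therefore
$$
2\int_C\tr\Big(\phi\Big(\frac{i}{2\pi}F_{V_\beta\otimes W_\beta}+\frac12c_1(TC)\Big)\Big).
$$
By \eqref{eqn:flow}, the variation of $D_\beta(t)$ has this form up to $O(\delta)$. Using \eqref{eqn:W},
$$
\frac{d\ell}{dt}=\frac1\pi\int_C\tr\big(\phi\,(iF_B-\beta\omega)\big)+O(\delta),
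$$
and the lemma follows.
\end{proof}

\subsection{A Green current}
Put $\kappa=d/(2\pi)^{m-2}$, so that $\kappa\,\omega^{m-2}$ is cohomologous to the current of integration $[C]$.

\begin{lem}\label{lem:green}
There are a real $(m-3,m-3)$-current $g$, a function $\psi$, and a current $\gamma$ of degree $2m-5$ on $\PP$ with
$$
dd^cg=[C]-\kappa\,\omega^{m-2},\qquad \omega\wedge g=\psi\,\omega^{m-2}+d\gamma .
$$
They are smooth off $C$. The coefficients of $g$, its first derivatives, $\psi$ and $\gamma$ are integrable.
\end{lem}

\begin{proof}
Let $G$ be the Green operator of the Hodge Laplacian, and let $\Gamma=G([C]-\kappa\omega^{m-2})$. Then $\Gamma$ is smooth off $C$, has integrable first derivatives, and equals $d(d^*G\Gamma)$. Let $\Lambda$ be the adjoint of multiplication by $\omega$. The K\"ahler identities give $dd^c\Lambda\Gamma=-\Delta\Gamma$, so we take $g=-\Lambda\Gamma$. The Lefschetz commutation relation gives
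$$
\omega\wedge\Lambda\Gamma=\Lambda(\omega\wedge\Gamma)+(m-3)\Gamma .
$$
Since $\omega\wedge\Gamma$ has top degree, the first term on the right is a function times $\omega^{m-2}$. The second term is exact.
\end{proof}

Fix $\chi\in C_c^\infty(-1,1)$ with $\chi\geq0$ and $\int\chi=1$. For a function $f(t)$, and for a current $U$ of top degree on the cylinder, write
$$
\langle f\rangle(s)=\int\chi(t-s)f(t)\,dt,\qquad \langle U\rangle(s)=\int\chi(t-s)\,U .
$$
On $U_j$ the current $T$ is the smooth form $\tr F_A^2$. So for $s\in I_j$ we may pair it with currents that are smooth off $\R\times Y$. If $\theta$ is such a current, of degree $n-5$, then $dT=0$ gives
\begin{equation}\label{eqn:stokes}
\frac{d}{ds}\langle T\wedge dt\wedge\theta\rangle=\langle T\wedge d\theta\rangle .
\end{equation}
Define
$$
H=\langle T\wedge dt\wedge(\alpha\wedge g-\gamma)\rangle,\qquad
Q=\langle T\wedge dt\wedge d^cg\rangle,\qquad
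\Phi(s)=\int_{-\infty}^s\langle T\wedge\omega^{m-2}\rangle .
$$
The function $\Phi$ is defined for all $s\ll0$ and does not depend on $C$. By Lemma \ref{lem:T} and \eqref{eqn:mono},
\begin{equation}\label{eqn:Phi}
\Phi(s)=c_m\int_{-\infty}^s\langle\rho\rangle+O(e^s).
\end{equation}
In particular $\Phi\geq-Ce^s$, and $\Phi(s)\to0$ as $s\to-\infty$.

Along a sequence in the intervals $I_j$ that defines a tangent cone, the translates of $T$ converge weakly, and they converge smoothly near $\R\times Y$. So we may pass to the limit in $H$ and $Q$. By Proposition \ref{prop:cone}, $T_c$ is pulled back from $\PP$. Hence $T_c\wedge dt\wedge\theta=0$ whenever $\theta$ is pulled back from $\PP$, because this top degree current is annihilated by $\iota_\xi$. We conclude that $H$ is bounded on $\bigcup I_j$ and that $\sup_{I_j}|Q|\to0$. By Proposition \ref{prop:connection}, we also get
\begin{equation}\label{eqn:height}
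\lim_j\big(H(s_j)-H(s'_j)\big)=2\pi\int_{Z-Z'}g .
\end{equation}

The intervals $I_j$ may be arbitrarily long, so it is important that the next identity holds with no error term.

\begin{lem}\label{lem:exact}
For large $j$, we have $Q+\kappa\Phi=\langle\cs\rangle-c_0$ on $I_j$.
\end{lem}

\begin{proof}
Take two points $s<s'$ of $\bigcup I_j$, possibly in different intervals. The connections $A_\nu$ are smooth on the whole half cylinder. Let $Q_\nu$ be defined like $Q$, with $T_\nu=\tr F_{A_\nu}^2$ in place of $T$. By \eqref{eqn:stokes} for $T_\nu$ and Lemma \ref{lem:green},
\begin{equation}\label{eqn:Qnu}
Q_\nu(s')-Q_\nu(s)+\kappa\int_s^{s'}\langle T_\nu\wedge\omega^{m-2}\rangle
=\int\chi(u)\int_{[s+u,s'+u]\times Y}T_\nu\;du .
\end{equation}
Over $[s-1,s+1]\times Y$ and $[s'-1,s'+1]\times Y$, identify the bundles so that $A_\nu\to A$ smoothly, and let $\cs_\nu$ be the Chern-Simons functional of $A_\nu$ relative to $p^*B$.

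Close up $[s+u,s'+u]\times Y$ by attaching a collar and a disc bundle over $C$ at each end. On the collars, interpolate linearly between $A_\nu$ and $p^*B$. On the disc bundles use the connections pulled back from $C$, for which $\tr F^2=0$. The integral of $\tr F^2$ over a closed oriented four-manifold lies in $4\pi^2\Z$. Thus
$$
\int_{[s+u,s'+u]\times Y}T_\nu=\cs_\nu(s'+u)-\cs_\nu(s+u)+4\pi^2k_\nu,\qquad k_\nu\in\Z ,
$$
and by continuity $k_\nu$ does not depend on $u$. Insert this in \eqref{eqn:Qnu} and let $\nu\to\infty$. We find that any two values of
$$
Q+\kappa\Phi-\langle\cs\rangle+c_0
$$
on $\bigcup I_j$ differ by an element of $4\pi^2\Z$. This function tends to zero uniformly on $I_j$, so it vanishes there for large $j$.
\end{proof}

\subsection{A second monotonicity formula}
Call a function on $\bigcup I_j$ \emph{negligible} if its $L^1$-norm on $I_j$ tends to zero.

\begin{prop}\label{prop:second}
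Up to a negligible function,
\begin{equation}\label{eqn:second}
\frac{d}{ds}\big(H+4\pi^2\langle\ell\rangle\big)=-\kappa\,\Phi-2\pi\big\langle\|\phi\|_C^2\big\rangle .
\end{equation}
Consequently,
\begin{equation}\label{eqn:bounded}
\sup_j\int_{I_j}\Big(|\Phi|+\big\langle\|\phi\|_C^2\big\rangle\Big)ds<\infty .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eqn:stokes} and Lemma \ref{lem:green},
$$
\frac{dH}{ds}=\langle\psi\,T\wedge\omega^{m-2}\rangle+\langle T\wedge dg\wedge\alpha\rangle .
$$
The first term is negligible. Indeed, over $\N$ the form $T\wedge\omega^{m-2}$ is $O(\delta)$ by Lemmas \ref{lem:T} and \ref{lem:speed}, and $\psi$ is integrable. Outside $\N$, the function $\psi$ is bounded and $|T\wedge\omega^{m-2}|\leq C(\rho+e^t\e)$.

The forms $dg\wedge d^ct$ and $dt\wedge d^cg$ have the same component of type $(m-2,m-2)$. So the difference between the second term and $Q$ involves only the components of $T$ that are not of type $(2,2)$. Estimating separately over $\N$ and its complement as before, we see that this difference is $O(e^s)$. Hence $dH/ds-Q$ is negligible, and \eqref{eqn:second} follows from Lemmas \ref{lem:exact} and \ref{lem:cs}.

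To get \eqref{eqn:bounded}, integrate over $I_j$, using that $H$ and $\ell$ are bounded and $\Phi\geq-Ce^s$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
Let $C_1,C_2\subset\N$ be test curves, with Green currents $g_1,g_2$. We subtract the two versions of \eqref{eqn:second}. The terms $\kappa\Phi$ cancel. Since $\N$ is connected and $d_A\phi=O(\delta^{1/2})$, the oscillation of $|\phi|$ over $C_1\cup C_2$ is $O(\delta^{1/2})$. The two curves have the same area, so
$$
\big|\,\|\phi\|_{C_1}^2-\|\phi\|_{C_2}^2\big|\leq C\big(\delta^{1/2}\|\phi\|_{C_1}+\delta\big).
$$
After applying $\langle\cdot\rangle$, this is negligible by \eqref{eqn:delta}, \eqref{eqn:bounded} and the Cauchy-Schwarz inequality. Now integrate over $I_j$. Each of the two functions $\ell$ has the same limit at both ends, so \eqref{eqn:height} gives
\begin{equation}\label{eqn:heights}
\int_{Z-Z'}(g_1-g_2)=0 .
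\end{equation}

The measures $\eta$ and $\eta'$ have the same mass per unit length, and $A_c\cong A_c'$. So $Z-Z'$ has degree zero. As in Lemma \ref{lem:green}, $v=-\Lambda G(Z-Z')$ is a $(1,1)$-current, smooth off the supports of the cycles, with $dd^cv=Z-Z'$. The singular supports of $v$ and $g_1-g_2$ are disjoint. Integrating by parts, \eqref{eqn:heights} becomes
\begin{equation}\label{eqn:v}
\int_{C_1}v=\int_{C_2}v\qquad\text{for all test curves }C_1,C_2\subset\N .
\end{equation}

Perturb the equations of a test curve in $\N$ so that the surface $S=\{f_1=\dots=f_{m-3}=0\}$ meets the union of the supports of $Z$ and $Z'$ transversely, and only at smooth points. (If $m=3$, then $S=\PP$.) By transversality $v$ restricts to $S$, and $dd^c(v|_S)=\sum_y n_y[y]$. Here the sum is finite, and $n_y$ is the coefficient in $Z-Z'$ of the component through $y$.

For all $f,f'$ near $f_{m-2}$, the curves $S\cap\{f=0\}$ and $S\cap\{f'=0\}$ are test curves in $\N$. By \eqref{eqn:v} and the Poincar\'e-Lelong formula on $S$,
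$$
\sum_y n_y\log|f/f'|(y)=0 .
$$
Fix $f'$. The left side is a real analytic function of the polynomial $f$ on the complement of the hyperplanes $\{f(y)=0\}$. This complement is connected, so the function vanishes identically. The hyperplanes are distinct, and letting $f$ approach a general point of one of them gives $n_y=0$. Every component of $Z$ or $Z'$ meets $S$, so $Z=Z'$. By Proposition \ref{prop:cone}(2), $\eta=\eta'$. \qed

\section{Uniqueness of tangent cones}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}
By \eqref{eqn:mono}, $s\mapsto\e_s$ is a continuous path in a set of measures that is compact and metrizable in the weak topology. Let $(A_c,\eta)$ be a tangent cone. Choose a test curve missing $p(\Sigma)$, and a connected neighborhood $\N$ of it whose closure also misses $p(\Sigma)$. By (R), there is $\epsilon>0$ such that every tangent cone whose measure lies within distance $\epsilon$ of $\eta$ has no singularities over $\overline\N$.

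Suppose that $\e_s$ does not converge to $\eta$ as $s\to-\infty$. After decreasing $\epsilon$, we can find intervals $I_j=[s_j,s'_j]$ with $s_j'\to-\infty$, such that
$$
\e_{s'_j}\to\eta,\qquad {\rm dist}(\e_{s_j},\eta)=\epsilon,\qquad {\rm dist}(\e_s,\eta)\leq\epsilon\ \text{ for }s\in I_j .
$$
These intervals are regular over $\N$. Along a subsequence both endpoints define tangent cones, and these have different measures. This contradicts Proposition \ref{prop:key}.

So $\e_s\to\eta$, and every sequence of compact intervals tending to $-\infty$ is regular over $\N$. Any two tangent cones arise from the endpoints of such a sequence, and so they are equal by Proposition \ref{prop:key}.

Finally, \eqref{eqn:bounded} now holds for every such sequence of intervals, after passing to a subsequence. Hence $\Phi$ is integrable near $-\infty$. By \eqref{eqn:Phi} and Fubini's theorem, $\int|t|\,d\rho<\infty$. Since $\rho\geq|\iota_{\partial_t}F_A|^2dV$, this gives \eqref{eqn:log}. \qed

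\smallskip
Corollary \ref{cor:almost} follows from Theorem \ref{thm:main} and Proposition \ref{prop:cone}.

\subsection{Proof of Theorem \ref{thm:six}}\label{sec:six}
We identify $\Lambda^2T_x^*M$ with $\mathfrak{so}(6)$.

\begin{lem}\label{lem:linear}
If $n=6$, then either $\V_x\subset\su(3)$ for some orthogonal complex structure, or $[\V_x,\V_x]$ is orthogonal to $\V_x$.
\end{lem}

\begin{proof}
In a suitable oriented orthonormal basis, $\Omega_x=\sum a_k\omega_k$ with $\omega_k=e^{2k-1}\wedge e^{2k}$. Reversing the orientations of two of the three coordinate planes changes the signs of two of the $a_k$. Such a basis determines a complex structure with K\"ahler form $\sum\omega_k$.

Let $P_k\subset\Lambda^2$ be the tensor product of the two planes other than the $k$-th. Write $P_k=P_k^+\oplus P_k^-$, where $P_k^-$ has type $(1,1)$ and $P_k^+$ has type $(2,0)+(0,2)$. The operator $K=1+*(\Omega_x\wedge\cdot)$, whose kernel is $\V_x$, acts on $P_k^\pm$ as $1\pm a_k$. On the span of the $\omega_k$, which is an abelian subalgebra, it acts by
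$$
K_0=\begin{pmatrix}1&a_3&a_2\\a_3&1&a_1\\a_2&a_1&1\end{pmatrix},\qquad
\det K_0=1-\sum a_k^2+2a_1a_2a_3 .
$$

If no $|a_k|$ equals $1$, then $\V_x=\ker K_0$ is abelian.

If all $|a_k|=1$ and $a_1a_2a_3=-1$, we may assume that all $a_k=-1$. Then $\det K_0\neq0$ and $\V_x=\bigoplus P_k^+=\mathfrak u(3)^\perp$. Brackets of its elements lie in $\mathfrak u(3)$.

In the remaining cases we may assume that $a_1=1$ and that no $a_k$ equals $-1$. Then $\V_x\subset\ker K_0\oplus\bigoplus P_k^-$, and $\det K_0=-(a_2-a_3)^2$. The kernel of $K_0$ is zero if $a_2\neq a_3$. It is spanned by $\omega_2-\omega_3$ if $a_2=a_3\neq1$, and by all $\omega_k-\omega_l$ if $a_2=a_3=1$. In each case $\V_x\subset\su(3)$.
\end{proof}

In the first alternative, Theorem \ref{thm:main} applies. We show that in the second every tangent cone is trivial.

An $\Omega_x$-ASD instanton on an open subset of $\R^6$ is Yang-Mills. Write its curvature as $F=\sum\sigma_k\otimes f_k$, for a basis $\sigma_k$ of $\V_x$. The cubic term in the Bochner formula is a multiple of
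$$
\sum_{j,k,l}\langle[\sigma_j,\sigma_k],\sigma_l\rangle\,\langle[f_j,f_k],f_l\rangle ,
$$
which vanishes. So in the Euclidean metric
\begin{equation}\label{eqn:bochner}
\sum_k\partial_k^2|F|^2=2|\nabla F|^2 .
\end{equation}

A tangent cone $(A_c,\eta)$ is a limit of dilations of the smooth connections $A_\nu$. Suppose their curvatures were unbounded on a compact subset of $\R^6\setminus\{0\}$. The usual point-picking and rescaling would then produce a smooth nonflat $\Omega_x$-ASD instanton on $\R^6$, with $\int_{B_R}|F|^2\leq CR^2$ by monotonicity. This contradicts the mean value inequality for the subharmonic function $|F|^2$. Hence $A_c$ is smooth off the origin, and $\eta=|F_{A_c}|^2dV$.

In the Euclidean norm, $|F_{A_c}|^2=r^{-4}u$ for a smooth function $u$ on $S^5$. As $r^{-4}$ is harmonic on $\R^6\setminus\{0\}$, integrating \eqref{eqn:bochner} over $S^5$ gives $\nabla F_{A_c}=0$. So $|F_{A_c}|$ is both constant and homogeneous of degree $-2$, and it vanishes. The cone is the trivial connection with $\eta=0$. \qed

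\smallskip
In both alternatives, the singular set of the unique tangent cone is a finite, possibly empty, union of $2$-planes. If $\eta=|F_{A_c}|^2dV$, it is empty, since reflexive sheaves on $\PP^2$ are locally free. Corollary \ref{cor:planes} now follows from (R).

\end{document}
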